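\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbf A}
\newcommand{\Ab}{\bar{\mathbf A}}
\newcommand{\q}{\mathbf q}
\newcommand{\f}{\mathsf f}
\newcommand{\Br}{\mathsf B}
\newcommand{\Mal}{\mathsf D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
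\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\uL}{\underline L}
\newcommand{\tW}{\widetilde W}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\Osc}{\mathrm{Osc}}
\newcommand{\Ex}{\mathrm{Ex}}

\title{Optimal hydrodynamic limit for convex $\nabla\varphi$-interface models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rate of convergence in the hydrodynamic limit of the $\nabla\ph$-interface model on the torus. At mesh size $\ep$, the $L^2$ distance between the Langevin dynamic and its deterministic limit is of order $\ep$ in dimension $d\ge3$ and $\ep|\ln\ep|^{1/2}$ in dimension $2$. We prove matching upper and lower bounds, with Gaussian tails, for every Lipschitz initial profile and every coercive convex potential whose Hessian is polynomially bounded. No lower bound on the Hessian is assumed. For degenerate convex potentials this gives the optimal rate left open by Dario~\cite{D2}.
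\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the $\nabla\ph$ model, an interface is a real function $\ph$ on a lattice of dimension $d\ge2$. Its energy is $\sum_xV(\nabla\ph(x))$, where $\nabla\ph(x):=(\ph(x+e_i)-\ph(x))_{1\le i\le d}$. We assume that the potential $V\in C^{1,1}_{\rm loc}(\R^d)$ is convex and that, for some $K,r\ge1$,
\begin{equation}\label{H}
\lim_{|\xi|\to\infty}V(\xi)=\infty,\qquad |D^2V(\xi)|\le K(1+|\xi|)^r\quad\text{for almost every }\xi.\tag{H}
\end{equation}
Let $\T:=\R^d/\Z^d$, let $N\ge2$ be an integer, and put $\ep:=1/N$, $\T_N:=(\Z/N\Z)^d$ and $\T^\ep:=\ep\T_N$. Given $f:\T\to\R$ and independent standard Brownian motions $B^\ep(x)$, the rescaled Langevin dynamic is
\begin{equation}\label{SDE}
du^\ep(t,x)=\nabla^\ep\cdot DV(\nabla^\ep u^\ep)(t,x)\,dt+\sqrt2\,dB^\ep_t(x),\qquad u^\ep(0,x)=f(x),\qquad x\in\T^\ep,
\end{equation}
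where $\nabla^\ep:=\ep^{-1}\nabla$. Its macroscopic behaviour is described by the surface tension
\begin{equation}\label{sigma}
\bar\sigma(p):=-\lim_{N\to\infty}\frac1{N^d}\ln\frac{\int\exp(-\sum_{x\in\T_N}V(p+\nabla\ph(x)))\,d\ph}{\int\exp(-\sum_{x\in\T_N}V(\nabla\ph(x)))\,d\ph},
\end{equation}
in which one integrates over functions of mean zero, and by the equation
\begin{equation}\label{PDE}
\partial_t\bar u=\nabla\cdot D\bar\sigma(\nabla\bar u)\quad\text{in }(0,\infty)\times\T,\qquad\bar u(0,\cdot)=f.
\end{equation}
We are interested in the size of
\[
\Err_\ep(t):=\Big(\ep^d\sum_{x\in\T^\ep}|u^\ep(t,x)-\bar u(t,x)|^2\Big)^{1/2}.
\]
Dario~\cite[Theorem 1.1]{D2} treated smooth $f$ and convex $V\in C^2$ whose Hessian is comparable to $|\xi|^{r-2}I_d$ outside a ball, with $r>2$. He bounded $\int_0^1\Err_\ep^2$ by $\ep^\theta$, where $\theta\simeq1/(100dr)$, times a random variable with tail $\exp(-c|\ln t|^{r/(r-2)})$. The optimal rate was left open. We show that it is
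\[
\delta_\ep:=\ep|\ln\ep|^{1/2}\quad\text{if }d=2,\qquad\delta_\ep:=\ep\quad\text{if }d\ge3.
\]

\begin{theorem}[Optimal hydrodynamic limit]\label{main}
Let $d\ge2$, let $V$ be a convex potential satisfying~\eqref{H} and let $f$ be Lipschitz. The limit~\eqref{sigma} exists, belongs to $C^{1,1}_{\rm loc}$ and is locally uniformly convex. Let $\bar u$ be the unique weak solution of~\eqref{PDE} with bounded gradient. There are $c,C\in(0,\infty)$, depending only on $d$, $V$ and $\|\nabla f\|_\infty$, such that for all $\lambda\ge0$,
\begin{equation}\label{upper}
\PP\Big[\sup_{0\le t\le1}\Err_\ep(t)>C\delta_\ep+\lambda\ep^{d/2}\Big]\le e^{-\lambda^2/4}
\end{equation}
and, if $\ep\le c$,
\begin{equation}\label{lower}
\PP\Big[\Big(\int_0^1\Err_\ep(t)^2\,dt\Big)^{1/2}<c\,\delta_\ep-\lambda\ep^{d/2}\Big]\le e^{-\lambda^2/4}.
\end{equation}
\end{theorem}

\begin{remark}
Some comments on the statement are in order.
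\begin{itemize}
\item The squared error estimated in~\cite{D2} is thus of exact order $\ep^2$, with a factor $|\ln\ep|$ if $d=2$. The lower bound holds for every admissible pair $(V,f)$.
\item Assumption~\eqref{H} covers the class of~\cite{D2}, the anisotropic potentials such as $\sum_i|\xi_i|^4$ that were set aside there, and potentials of linear growth whose Hessian vanishes on unbounded regions. A convex function that is not affine on any line becomes coercive after subtracting a linear function, which does not change~\eqref{SDE}.
\item The proof also compares the microscopic gradients with local equilibrium; see~\eqref{localeq}.
\item We do not treat potentials outside $C^{1,1}_{\rm loc}$, such as $|\xi|$, superpolynomial growth, or Dirichlet boundary conditions.
\end{itemize}
\end{remark}

\subsection{Related works}

For uniformly convex potentials the hydrodynamic limit is due to Funaki and Spohn~\cite{FS}, and to Nishikawa~\cite{Ni} with Dirichlet conditions. Some non-convex potentials are treated in~\cite{DNV}. Armstrong and Dario~\cite{AD} recast the problem as one of homogenization. For uniformly convex $V$ with Dirichlet conditions they obtained the rate $\ep^{1/2}$, with a logarithm if $d=2$. The extension~\cite{D2} to degenerate potentials uses the moderated environments of Mourrat and Otto~\cite{MO} and Biskup and Rodriguez~\cite{BR}. Equilibrium fluctuations for degenerate convex potentials are estimated in~\cite{MP,D1}.

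In nonlinear elliptic homogenization, optimal rates were obtained by Fischer and Neukamm~\cite{FN} and Clozeau and Gloria~\cite{CG}. We take from them the principle that the derivative of the corrector with respect to the slope should be estimated by a sensitivity calculus, in the tradition of~\cite{NS,GO}. Our regularity theory follows the scheme of Avellaneda and Lin~\cite{AL} and Armstrong and Smart~\cite{AS}; see~\cite{ABM,AFK} for parabolic and linearized equations. The resulting heat kernel bounds are of the type proved in~\cite{DD,MaO} under uniform ellipticity.

\subsection{Sketch of proof}

Let $\ph_p$ be the stationary dynamic with slope $p$ and let $\A:=D^2V(p+\nabla\ph_p)$.

\emph{Moderation.} The forward--backward martingale decomposition of Lyons and Zheng~\cite{LZ} shows that time averages satisfy approximate integration by parts formulas. Hence the time average of $\A$ is positive definite away from sites where the gradient stays large. Such sites form small clusters, and a Cram\'er--Rao inequality gives coercivity inside them. This is Section~\ref{s:mod}.

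\emph{Regularity.} By Gaussian isoperimetry and the sublinearity of $\ph_p$, a typical environment is close to one in any given event of probability $1/4$ (Section~\ref{s:sub}). With a Meyers estimate, this yields an algebraic rate of homogenization for the linearized equation, and then a Lipschitz estimate (Section~\ref{s:reg}). Sharp bounds on the dependence of $\partial_p\ph_p$ on the noise follow (Section~\ref{s:sens}).

\emph{Two-scale expansion.} We evaluate the stationary \emph{flux} at the local slope of $\bar u$ and use it as the source in a heat equation. The main error is then a single centred commutator, whose variance has the optimal size (Section~\ref{s:hydro}). No second derivative in $p$ is needed.

\subsection{Convention for constants}

We enlarge $K$ so that $V(\xi)\ge|\xi|/K-K$ and $|V(0)|+|DV(0)|\le K$. All slopes satisfy $|p|\le M$, where $M$ is arbitrary until Section~\ref{s:hydro} and equals $\|\nabla f\|_\infty+2$ there. Constants $c,C$ and small exponents depend only on $(d,K,r,M)$, and we assume $N\ge C$. The letter $\eta$ denotes an exponent that can be taken arbitrarily small; in $R^{C\eta}$, the constant $C$ is independent of $\eta$. Until the last step of the paper we assume, qualitatively, that $V$ is smooth with derivatives of polynomial growth.

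\section{Preliminary results and notation}

\subsection{Notation}

Put $m:=N^{-2}$, and $g:=\ln N$ if $d=2$, $g:=1$ otherwise. Functions on $\T_N$ are identified with periodic functions on $\Z^d$, and $\|\cdot\|_2$ is the norm of $\ell^2(\T_N)$. We write $\nabla\cdot F(x):=\sum_i(F_i(x)-F_i(x-e_i))$ and $\Lambda_R:=[-R,R]^d\cap\Z^d$. The symbol $\iint$ stands for an integral in time and a sum in space.

A \emph{cell} $X=(n,x)\in\Z\times\Z^d$ is the set $[n,n+1)\times\{x\}$, and $|X|:=1+|n|^{1/2}+|x|_\infty$. We define
\[
|F|_X:=\sup_{n\le t<n+1}|F(t,x)|,\qquad\|F\|_X:=\int_n^{n+1}|F(t,x)|\,dt,\qquad[F]_X:=\sup_{n\le t\le n+1}\Big|\int_n^tF(s,x)\,ds\Big|.
\]
If $\mathrm{TV}_X$ denotes total variation in time on the cell, integration by parts gives
\begin{equation}\label{product}
[F\zeta]_X\le C[F]_X(|\zeta|_X+\mathrm{TV}_X\zeta).
\end{equation}
The cylinder $Q_R(X)$ is the union of the cells $(n',x')$ with $|n'-n|\le R^2$ and $x'\in x+\Lambda_R$, and $Q_R:=Q_R(0)$. It extends in both directions of time. We write $(F)_Q$ for averages and $\uL^q(Q)$ for normalized norms. A function of the cell is regarded as a piecewise constant function of $(t,x)$.

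For a random variable, $\Xi=\cO(a)$ means that $\|\Xi\|_{L^q(\PP)}\le C_qa$ for every finite $q$. An event depending on a scale $R$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C_qR^{-q}$ for every $q$. This property survives intersections of polynomially many events, and in proving it we may assume that $R$ is large.

Finally, let $\Br_\xi(z):=V(\xi+z)-V(\xi)-DV(\xi)\cdot z\ge0$. For $b_1,b_2\in\R^d$ we use the notation
\[
F:=DV(b_2)-DV(b_1),\qquad\cM:=F\cdot(b_2-b_1)\ge0.
\]
The tangent inequality for the convex function $\Br_{b_1}$ at $b_2-b_1$ gives
\begin{equation}\label{young}
\Br_{b_1}(b_2-b_1)\le\cM,\qquad F\cdot z\le\cM+\Br_{b_1}(z)\quad\text{for all }z.
\end{equation}

\subsection{Classical results}

\begin{itemize}
\item[(T1)] Under a log-concave measure, the moments of a seminorm are comparable~\cite{Bo}. A real log-concave variable of variance $v$ has density at most $Cv^{-1/2}$.
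\item[(T2)] Let $\mu\propto e^{-H}$ with $H$ smooth and convex, and let $\mu(\cA)>0$. There is a coupling of $\ph\sim\mu$ and $\ph'\sim\mu(\cdot\,|\cA)$ such that $\E[H(\ph')-H(\ph)-DH(\ph)\cdot(\ph'-\ph)]\le-\ln\mu(\cA)$; see~\cite{BL} and~\cite[Proposition 1]{CE}.
\item[(T3)] Let $B$ be a family of independent two-sided Brownian motions indexed by $\T_N$, and consider shifts $dB+h\,dt$ with $h\in L^2(\R\times\T_N)$. If $\PP[\cA]\ge1/8$, then outside an event of probability $Ce^{-c\lambda^2}$ some shift with $\|h\|_{L^2}\le\lambda$ lies in $\cA$. A functional that is $L$-Lipschitz in $h$ exceeds its mean by more than $\lambda L$ with probability at most $e^{-\lambda^2/2}$~\cite{Le}. If $\Mal$ is the Malliavin derivative and $q\ge2$, then~\cite{Pi}
\[
\|\Xi-\E\Xi\|_{L^q}^2\le C_q\int_\R\sum_{z\in\T_N}\|\Mal_{s,z}\Xi\|_{L^q}^2\,ds.
\]
\item[(T4)] Call two sites $*$-adjacent if their $\ell^\infty$ distance is $1$. Let $\mathcal C\subset\Z^d$ be finite and $*$-connected. The sites of the infinite nearest-neighbour component of $\Z^d\setminus\mathcal C$ that are $*$-adjacent to $\mathcal C$ form a nearest-neighbour connected set~\cite{Ke,Ti}.
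\item[(T5)] (Gehring's lemma~\cite{GS,ZG}.) Let $\theta\in(0,1)$, $a\ge2$ and $u,h\ge0$. Suppose that $(u)_Q\le C(u^\theta)_{aQ}^{1/\theta}+(h)_{aQ}$ for all parabolic cylinders of $\R^{1+d}$ with $aQ\subset aQ'$. Then $\|u\|_{\uL^{1+\delta}(Q')}\le C(u)_{aQ'}+C\|h\|_{\uL^{1+\delta}(aQ')}$ for all sufficiently small $\delta>0$.
\end{itemize}

\subsection{Gibbs measure and Langevin dynamics}

We add a small mass to the stationary model. Let
\[
H_0(\ph):=\sum_{x\in\T_N}V(p+\nabla\ph(x)),\qquad H:=H_0+\tfrac m2\|\ph\|_2^2,\qquad\mu(d\ph):=Z_p^{-1}e^{-H}d\ph\quad\text{on }\R^{\T_N}.
\]
Two solutions of
\begin{equation}\label{stat}
d\ph=\big(\nabla\cdot DV(p+\nabla\ph)-m\ph\big)dt+\sqrt2\,dB
\end{equation}
with the same noise approach each other at rate $e^{-mt}$ in $\ell^2$. So there is a unique stationary solution $\ph=\ph_p$ on $\R\times\T_N$, and it is a function of $B$. It is centred, reversible with marginal $\mu$, and stationary in space. We write
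\[
b=b_p:=p+\nabla\ph_p,\qquad\A:=D^2V(b),\qquad\cL:=\nabla\cdot\A\nabla.
\]
Let $P(t,x;s,y)$ be the fundamental solution of $\partial_t+m-\cL$ on $\T_N$, extended by $0$ for $t<s$. Its $\ell^2$ operator norm is at most $e^{-m(t-s)}$. At fixed $N$, this justifies differentiating $\ph_p$ in $p$ and in $B$, in every $L^q(\PP)$. We have $\Mal_{s,z}\ph(t,x)=\sqrt2P(t,x;s,z)$. For a unit vector $e$, the derivative $e\cdot\partial_p\ph_p$ is the case $\nu=m$ of the stationary solution of
\begin{equation}\label{corr}
(\partial_t+\nu)\psi=\nabla\cdot\q,\qquad\q:=\A(e+\nabla\psi),\qquad\nu\in(0,1].
\end{equation}

Integration by parts under $\mu$ gives $\E[\nabla\ph\cdot DV(b)+m\ph^2]=1$. By convexity, $\E[V(b)+m\ph^2]\le V(p)+1$. Using (T1), and~\eqref{stat} on a unit time interval, we get
\begin{equation}\label{moments}
|b|_X+\sqrt m\,|\ph|_X=\cO(1).
\end{equation}
Integrating along lines and using coercivity, we also have
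\begin{equation}\label{intHess}
\int_{|\xi|\le\lambda}D^2V(\xi)\,d\xi\ge cI_d\qquad\text{for }\lambda\ge C.
\end{equation}

\begin{lemma}\label{l:static}
We have $\E\A\ge cI_d$. Moreover, for $\lambda\ge C$ and $S\subset\T_N$,
\[
\mu\big[|b(y)|>\lambda\text{ for all }y\in S\big]\le e^{-c\lambda|S|}.
\]
\end{lemma}

\begin{proof}
Condition on the heights outside $\{e_1,\dots,e_d\}$. With probability at least $1/2$, those in $\Lambda_2$ are within $C$ of $\ph(0)$, and $m|\ph(0)|\le C/N$. The conditional density of $b(0)$ is then proportional to $e^{-h}$, where $h(\xi)\ge|\xi|/(2K)-C$ everywhere and $h(\xi)\le C_\lambda$ for $|\xi|\le\lambda$. So the density of $b(0)$ is at least $c_\lambda$ on that ball, and~\eqref{intHess} gives the first claim.

There is a ball $B_*$ of radius $c$, centred at a minimizer of $V$, on which $|DV|\le1/(2K)$. If $\xi\in B_*$ and $|\xi'|>\lambda\ge C$, then $\Br_\xi(\xi'-\xi)\ge\lambda/(4K)$. By (T2), the event $\cA$ in the statement satisfies $-\ln\mu(\cA)\ge|S|\,\mu[b(0)\in B_*]\,\lambda/(4K)$.
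\end{proof}

In the next lemma, $\partial_y$ is the derivative with respect to $\ph(y)$.

\begin{lemma}[Integration by parts for time averages]\label{l:LZ}
If $G$ is smooth with derivatives of polynomial growth, $q\ge2$ and $T\ge1$, then
\[
\Big\|\sup_{t\le T}\Big|\int_0^t(\partial_yG-G\,\partial_yH_0)(\ph(s))\,ds\Big|\Big\|_{L^q}\le C_q\big(T^{1/2}+T/N\big)\|G\|_{L^{2q}(\mu)}.
\]
\end{lemma}

\begin{proof}
We follow~\cite{LZ}. The Stratonovich integral $\int_0^tG\circ d\ph(y)$ equals $\mathsf m_t+I_t$, where $\mathsf m_t:=\sqrt2\int_0^tG\,dB(y)$ and $I_t:=\int_0^t(\partial_yG-G\partial_yH)\,ds$. It changes sign when time is reversed on $[0,T]$. Hence $2I_t=-\mathsf m_t-(\hat{\mathsf m}_T-\hat{\mathsf m}_{T-t})$, where $\hat{\mathsf m}$ is the martingale of the reversed process. Apply the Burkholder--Davis--Gundy inequality, and note that $\partial_y(H-H_0)=m\ph(y)=\cO(1/N)$.
\end{proof}

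Take $G=D^2V(b(x)+\xi)$ and $y=x+e_i$. We get $[D^3V(b+\xi)]_X=\cO(1)$, uniformly in $|\xi|\le1$. By Morrey's inequality in $\xi$, there is a variable $1\le\cD(X)=\cO(1)$ such that
\begin{equation}\label{davie}
[D^3V(b)]_X\le\cD(X),\qquad[D^2V(b+\xi)-D^2V(b)]_X\le\cD(X)|\xi|^{1/2}\quad\text{for }|\xi|\le1.
\end{equation}
This is an estimate in the spirit of Davie~\cite{Da}. It is the reason why no bound on $D^3V$ enters our constants.

\section{The moderated environment}\label{s:mod}

\subsection{Coercivity of the time-averaged environment}

\begin{proposition}\label{p:coer}
With overwhelming probability in the integer $T$, there is a set $S$ with $0\in S\subset\Lambda_T$ such that, for every $u:\Z^d\to\R$,
\begin{equation}\label{coer}
\sum_{y\in S}\int_0^T\nabla u(y)\cdot\A(t,y)\nabla u(y)\,dt\ge2\sum_{y\in S}|\nabla u(y)|^2.
\end{equation}
\end{proposition}

\begin{proof}
Write $\langle\cdot\rangle$ for the time average over $[0,T]$.

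\smallskip
\emph{Step 1. Very long times.} The semigroup of~\eqref{stat} has spectral gap at least $m$. By interpolation, it decays like $2e^{-2mt/q}$ on centred functions in $L^q(\mu)$. So the Poisson equation with right side $\A(0)-\E\A$ has a solution of size $\cO(N^2)$. The associated martingale has unit-time increments of size $\cO(N^2)$, and Burkholder's inequality gives $\langle\A(0)\rangle-\E\A=\cO(N^2T^{-1/2})$. If $T\ge N^5$, Lemma~\ref{l:static} shows that $S=\{0\}$ works.

From now on $T\le N^5$ and $\ell:=\lceil T^{1/(100d)}\rceil$. The box $\Lambda_{2\ell}$ embeds in $\T_N$, and the error in Lemma~\ref{l:LZ}, divided by $T$, is of order $T^{-1/5}$.

\smallskip
\emph{Step 2. Calm sites.} Call $y$ \emph{calm} at time $t$ if $|b(t,\cdot)|\le\lambda$ on $y+\Lambda_2$. Let $\cA_t$ be the event that some $*$-connected set of $\ell$ sites contains $0$ and has no calm site at time $t$, except possibly $0$. There are at most $C^\ell$ such sets. For each, the event forces $|b|>\lambda$ on one of at most $C^\ell$ sets of size at least $c\ell$. By Lemma~\ref{l:static} we can fix $\lambda\ge C$ so that $\PP[\cA_t]\le e^{-\ell}$.

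\smallskip
\emph{Step 3. Open sites.} Let $\theta\in C_c^\infty(\R^d;[0,1])$ equal $1$ for $|\xi|\le\lambda$. By~\eqref{intHess}, $A_0:=\int\theta D^2V/\int\theta\ge cI_d$. As $\theta(D^2V-A_0)$ has integral zero, integrating one variable at a time gives smooth matrix-valued functions $h_i$, bounded by $C$ and supported in $\{|\xi|\le C\}$, with $\sum_i\partial_ih_i=\theta(D^2V-A_0)$.

Let $H_y$ be the sum of the terms of $H_0$ that involve one of the heights $\ph(y+e_i)$. Let $\chi\in[0,1]$ be a smooth compactly supported function of the differences $\ph(z)-\ph(y)$, for $z\in(y+\Lambda_2)\setminus\{y+e_1,\dots,y+e_d\}$, equal to $1$ when $y$ is calm. Apply Lemma~\ref{l:LZ} to the bounded function $\chi e^{H_y}h_i(b(y))$ at the site $y+e_i$, and sum over $i$. The derivatives of $H_y$ and $H_0$ cancel, leaving
\[
\big\langle\chi e^{H_y}\theta(b(y))\,(\A(y)-A_0)\big\rangle=\cO(T^{-1/5}).
\]
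Therefore $C\langle\A(y)\rangle\ge(\langle\mathbf 1_{\{y\text{ calm}\}}\rangle-\cO(T^{-1/5}))I_d$.

Call $y$ \emph{open} if $\langle\A(y)\rangle\ge\ell^{-2}I_d$, and closed otherwise. W.o.p., each closed site of $\Lambda_\ell$ is calm for a fraction at most $C\ell^{-2}$ of the time. Let $\mathcal C$ be the $*$-cluster of $0$ in $\{0\}\cup\{\text{closed sites}\}$. On the preceding event, $|\mathcal C|\ge\ell$ implies $\langle\mathbf 1_{\cA_t}\rangle\ge1/2$, which has probability at most $2e^{-\ell}$. Thus $|\mathcal C|<\ell$ w.o.p.

\smallskip
\emph{Step 4. Compactly supported functions.} Put $\tilde\ph:=\ph-\ph((\ell+1)e_1)$. For $y,z\in\Lambda_\ell$, Lemma~\ref{l:LZ} with $G=\tilde\ph(z)$ and $G=\partial_zH_0$ gives
\[
\langle\tilde\ph(z)\partial_yH_0\rangle=\mathbf 1_{\{y=z\}}+\cO(\ell T^{-1/5}),\qquad\langle\partial_y\partial_zH_0\rangle=\langle\partial_yH_0\,\partial_zH_0\rangle+\cO(T^{-1/5}).
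\]
W.o.p.\ all these errors are at most $\ell^2T^{-1/5}$, and $|\tilde\ph|\le\ell^2$, $|\A|\le\ell$ on $[0,T]\times\Lambda_\ell$. Let $v$ be supported in $\Lambda_\ell$. The first identity and the Cauchy--Schwarz inequality give $\|v\|_2^2\le C\ell^{d+4}\langle(v\cdot DH_0)^2\rangle$. Since $\ell^{2d+6}\ll T^{1/5}$, the second identity then gives
\begin{equation}\label{CR}
\|v\|_2^2\le C\ell^{d+4}\sum_y\nabla v(y)\cdot\langle\A(y)\rangle\nabla v(y).
\end{equation}

\emph{Step 5. The conclusion.} Let $I$ be the complement of the infinite component of $\Z^d\setminus\mathcal C$, let $\partial$ be the connected set in (T4), and put $S:=I\cup\partial$. Every site of $\partial$ is open, and $\partial$ contains all outer neighbours of $I$. Given $u$, let $E:=\sum_S\nabla u\cdot\langle\A\rangle\nabla u$, and subtract a constant so that $u$ vanishes at a point of $\partial$. Then $|u|^2\le C\ell^{d+2}E$ on $\partial$ and on each $\partial+e_i$.

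For $v:=u\mathbf 1_I$, the gradient $\nabla v$ is supported in $S$, and $\sum_S|\nabla u-\nabla v|^2\le C\ell^{2d+2}E$. By~\eqref{CR}, $\sum_S|\nabla u|^2\le C\ell^{3d+7}E\le TE/2$.
\end{proof}

For $X=(n,x)$, let $\tau(X)$ be the smallest integer $T\ge2$ with the following two properties: $|b|\le T$ on $[n,n+T]\times(x+\Lambda_{T+2})$, and the translate to $X$ of~\eqref{coer} holds with the constant $1$ in place of $2$. Define $\tau_*(X)\ge\tau(X)$ in the same way, requiring $|b|\le T-1$ and the constant $2$. Proposition~\ref{p:coer} shows that both are $\cO(1)$. We put
\[
\cN(X):=[n,n+\tau(X))\times(x+\Lambda_{\tau(X)+2}).
\]

\subsection{Moderation for linear equations}

Let $W(X):=C\tau(X)^C$ with $C$ large. In particular $|\A|_X\le W(X)$, and $|X-Y|\le W(X)$ for $Y\subset\cN(X)$. Define
\[
\cE_u(X):=\|\nabla u\cdot\A\nabla u\|_X,\qquad\cG_u(X):=W(X)^{-1}|\nabla u|_X^2.
\]

\begin{lemma}\label{l:mod}
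If $\pm\partial_tu=\cL u+\f$ in $\cN(X)$, then
\begin{equation}\label{mod}
\cG_u(X)\le\sum_{Y\subset\cN(X)}|X-Y|^{-2d-6}\big(\cE_u(Y)+\|\f\|_Y^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We argue as in~\cite{MO}. Let $S$ be the set in the definition of $\tau=\tau(X)$. Fix $t_0\in[n,n+1]$, and let $\delta$ be the supremum of $|\nabla u(t,y)-\nabla u(t_0,y)|$ over $[n,n+\tau]\times S$. Coercivity, applied to $u(t_0,\cdot)$, gives $|\nabla u(t_0,x)|^2\le2\sum_Y\cE_u(Y)+C\tau^C\delta^2$. The equation and the bound $|\A\nabla u|^2\le|\A|\,\nabla u\cdot\A\nabla u$ give $\delta^2\le C\tau^C\sum_Y(\cE_u(Y)+\|\f\|_Y^2)$.
\end{proof}

Suppose that $\partial_tu=\cL u+\nabla\cdot G+\f$ on $\R\times\T_N$, that the sources have compact support, and that $u$ vanishes in the remote past. Testing with $u$ and using~\eqref{mod} to absorb $\sum_X\|G\|_X|\nabla u|_X$, we get
\begin{equation}\label{energy}
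\sum_{X\in\Z\times\T_N}\cG_u(X)\le C\sum_{X\in\Z\times\T_N}W(X)\|G\|_X^2+C\Big(\int\|\f(t)\|_2\,dt\Big)^2.
\end{equation}

\begin{remark}[Oscillating sources]\label{r:osc}
Let $(\partial_t+\nu-\cL)u=\nabla\cdot G$ with $\nu\in[0,1]$. Write $G=\bar G+\partial_t\Sigma$, where $\bar G$ is constant on cells and $\Sigma$ is continuous and vanishes at integer times. Then $|\bar G|_X+|\Sigma|_X\le3[G]_X$. The function $u-\nabla\cdot\Sigma$ solves the same equation with $G$ replaced by $\bar G+\A\nabla(\nabla\cdot\Sigma)-\nu\Sigma$. On $X$, this source is bounded by $CW(X)\max_{|Y-X|\le4}[G]_Y$. So, at the cost of a factor $W$, a source controlled in $[\,\cdot\,]$ can be treated as a bounded one.
\end{remark}

\subsection{Moderation for nonlinear equations}

The next lemma requires no bound on $b_2$, which will later be the gradient of the dynamic out of equilibrium.

\begin{lemma}\label{l:nonlin}
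There is a variable $\tW(X)=\cO(1)$, with $\tW\ge W$, that has the following property. Let $b_1,b_2$ be vector fields, with associated $F$ and $\cM$. Suppose that, in $\cN(X)$,
\[
\partial_tu=\nabla\cdot F+\f,\qquad\mathsf r:=|b_1-b|+|b_2-b_1-\nabla u|\le\tW(X)^{-1}.
\]
Then, with $\mathsf M:=\iint_{\cN(X)}\cM$ and $\mathsf E:=\iint_{\cN(X)}(\mathsf r^2+\f^2)$,
\[
|\nabla u|_X\le\tW(X)\,\Theta,\qquad\Theta:=\mathsf M^{1/2}+\mathsf M+\mathsf E^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $L:=\tau(X)\max_{\cN(X)}\cD$, and write $\lesssim$ for inequalities up to a factor $CL^C$. At the end, $\tW$ is chosen to be a larger factor of this form. Let $S$ be as above and put
\[
z:=\nabla u(n,\cdot),\qquad s:=\|z\|_{\ell^2(S)},\qquad\delta:=\sup_{[n,n+\tau]\times S}|\nabla u-z|.
\]
Optimizing~\eqref{young} over the unit ball gives $|F|\lesssim\cM^{1/2}+\cM$. Hence $\delta\lesssim\Theta$. It suffices to prove $s\lesssim\Theta$ when $s>\delta$.

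Set $\kappa:=(4L)^{-2}$ and $\theta:=\min(1/2,\kappa/s)$. By Taylor's formula, \eqref{davie} and coercivity,
\[
\int_n^{n+\tau}\sum_S\Br_b(\theta z)\,dt\ge\tfrac14\theta^2s^2.
\]
We have $|\Br_b(\theta z)-\Br_{b_1}(\theta z)|\lesssim\theta s\,\mathsf r$. Let $z':=b_2-b_1-z$, so that $|z'|\le\mathsf r+\delta$ and $2\theta|z'|\le1$. Convexity and~\eqref{young} give
\[
\Br_{b_1}(\theta z)\le\theta\,\Br_{b_1}(b_2-b_1)+(1-\theta)\Br_{b_1}\big(-\tfrac\theta{1-\theta}z'\big)\lesssim\theta\cM+\theta^2(\mathsf r+\delta)^2.
\]
Altogether, $\theta^2s^2\lesssim\theta\mathsf M+\theta^2\Theta^2+\theta s\min(\Theta,\tW^{-1})$. If $\theta=1/2$, this gives $s\lesssim\Theta$. Otherwise $\theta s=\kappa$ and the last term is absorbed, by the choice of $\tW$. We are left with $1\lesssim\Theta/s+\Theta^2/s^2$, which again gives $s\lesssim\Theta$.
\end{proof}

\section{Sublinearity of the Langevin dynamic}\label{s:sub}

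\begin{proposition}\label{p:size}
We have $|\ph|_X=\cO(\sqrt g)$ and $|\ph-\ph(0,0)|_X=\cO(\ln^{1/2}(1+|X|))$.
\end{proposition}

\begin{proof}
Let $\f:=\mathbf 1_x-\mathbf 1_0$, and let $v$ be the stationary solution of $(\partial_t+m-\cL)v=\f$. It is the derivative of $\ph$ with respect to an external field in the direction $\f$. This gives the Helffer--Sj\"ostrand formula
\[
s:=\mathrm{Var}_\mu[\ph(x)-\ph(0)]=\E[v(x)-v(0)]=\sum_y\E[\nabla v\cdot\A\nabla v+mv^2](y).
\]
Since $|\nabla\E v|^2\le\E W\,\E\cG_v$, Lemma~\ref{l:mod} gives $\|\nabla\E v\|_2^2\le C(s+1)$. Hence $s^2\le C(s+1)\mathsf R$, where $\mathsf R$ is the effective resistance between $0$ and $x$ in $\T_N$. It is at most $C\min(g,\ln(2+|x|))$. The spatial mean of $\ph$ is a centred Gaussian of variance $N^{2-d}\le1$. With (T1) and~\eqref{stat}, this proves the first claim and the bound on spatial increments.

For time increments with $|t|\ge N$, the first claim suffices. If $|t|\le N$, put $R:=1+|t|$ and take a probability density $\chi$ on $\Lambda_R$ with $\chi+R|\nabla\chi|\le CR^{-d}$. By~\eqref{stat}, $\sum\chi\,(\ph(t)-\ph(0))=\cO(1)$. We conclude with the spatial bound.
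\end{proof}

We now turn sublinearity into a concentration principle. Primes denote objects built from a second realization $B'$ of the noise.

\begin{proposition}\label{p:couple}
Let $\PP[\cA]\ge1/4$. With overwhelming probability in $R$, uniformly in $\cA$, there exists $B'\in\cA$ such that
\begin{equation}\label{close}
\frac1{|Q_R|}\sum_{X\subset Q_R}\big(|b-b'|_X+[\A-\A']_X\big)\le R^{-1/7}.
\end{equation}
\end{proposition}

\begin{proof}
Let $k:=\ph(0,0)$ if $R\le N$, and $k:=0$ otherwise. Let $\Omega_0$ be the event that $mk^2\le R^{-1}$ and that $|\ph-k|$, $|b|$, $\cD$ and $\tW$ are at most $R^\eta$ on $Q_{4R}$. It holds w.o.p.\ by Proposition~\ref{p:size}. By (T3), w.o.p.\ we have $B\in\Omega_0$ and there is a shift $B'\in\cA\cap\Omega_0$ with $\|h\|_{L^2}\le R^\eta$. In particular $(h^2)_{Q_{4R}}\le CR^{-2+2\eta}$.

The difference $u:=\ph'-\ph$ solves $\partial_tu=\nabla\cdot F-mu+\sqrt2h$, with $b_1=b$ and $b_2=b'$. Test with $\chi\,(u-k'+k)$, where $\chi$ is a cutoff between $Q_{2R}$ and $Q_{3R}$. As $|u-k'+k|+|F|\le R^{C\eta}$, we get $(\cM+mu^2)_{Q_{2R}}\le R^{-1+C\eta}$. Lemma~\ref{l:nonlin}, with $\mathsf r=0$, shows that the average of $|b-b'|_X$ over $Q_R$ is at most $R^{-1/2+C\eta}$.

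Next, compare $D^2V$ with its mollification at scale $\delta$, for both realizations. By~\eqref{davie},
\[
[\A-\A']_X\le R^{C\eta}\big(\delta^{1/2}+\delta^{-1}|b-b'|_X\big).
\]
Choose $\delta=R^{-1/3}$ and $\eta$ small.
\end{proof}

\begin{corollary}\label{c:avg}
For each $k$ there is $C_k$ such that $(W^k)_{Q_R}\le C_k$ w.o.p. Moreover $\sup_{R\ge1}(W^k)_{Q_R}=\cO(1)$.
\end{corollary}

\begin{proof}
It suffices to consider powers of $\tau$. The event that $(\tau_*^k)_{Q_R}\le C$ and $\tau_*\le R^\eta$ on $Q_R$ has probability at least $1/4$. Apply Proposition~\ref{p:couple} to it at scale $2R$. If $|b-b'|_Y+[\A-\A']_Y\le R^{-\eta}$ for all $Y\subset Q_{2R^\eta}(X)$, then $\tau(X)\le\tau_*'(X)$, by the margins in the definition of $\tau_*$. This condition fails for a fraction at most $R^{-1/7+C\eta}$ of the cells $X\subset Q_R$. Since $\tau\le R^\eta$ on $Q_R$ w.o.p., the first claim follows for small $\eta$. The second follows by summing the contributions of the exceptional events over dyadic $R$.
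\end{proof}

\section{Strict convexity of the surface tension}

For the solution of~\eqref{corr}, define the matrix $\Ab_\nu$ by $\Ab_\nu e:=\E\q$. Let $u:=e\cdot x+\psi$. Testing~\eqref{corr} with $\psi$ gives $e\cdot\Ab_\nu e=\E[\cE_u+\nu\psi^2]$. We also have $|\Ab_\nu e|^2\le\E|\A|\,\E\cE_u$. By Lemma~\ref{l:mod}, $1=|\E\nabla u|^2\le\E W\,\E\cG_u\le C\E[\cE_u+\nu\psi^2]$. Therefore, uniformly in $\nu$,
\begin{equation}\label{ellip}
c\le e\cdot\Ab_\nu e=\E[\cE_u+\nu\psi^2]\le|\Ab_\nu e|\le C.
\end{equation}
Let $\sigma_N(p):=-N^{-d}\ln(Z_p/Z_0)$. Then $D\sigma_N(p)=\E DV(b_p)$ and $D^2\sigma_N(p)=\Ab_m$.

\begin{proposition}\label{p:sigma}
The limit~\eqref{sigma} exists. For $|p|\le M$ we have $cI_d\le D^2\bar\sigma\le CI_d$ in the sense of distributions, and $|D\sigma_N-D\bar\sigma|\le C\sqrt g/N$.
\end{proposition}

\begin{proof}
We use a coupling as in~\cite{AD,D2}. For $N\le N'\le2N$, let $\ph'$ be the stationary dynamic on $\T_{N'}$ with mass $m'=N'^{-2}$, driven by the same noise as $\ph$ in $\Lambda_{N/3}$. There $u:=\ph'-\ph=\cO(\sqrt g)$ solves $\partial_tu=\nabla\cdot F+m\ph-m'\ph'$, with $b_1=b$ and $b_2=b'$. Also $|F|^2\le C(1+|b|+|b'|)^r\cM$.

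Let $\chi$ be a spatial cutoff between $\Lambda_{N/8}$ and $\Lambda_{N/4}$, so that $|\nabla\chi^2|\le C\chi/N+C/N^2$. Test with $\chi^2u$, take expectations and use stationarity in time. Young's inequality gives $\sum\chi^2\E\cM\le CgN^{d-2}$. At every site $\E F=D\sigma_{N'}-D\sigma_N$, so $|D\sigma_{N'}-D\sigma_N|\le C\sqrt g/N$. Hence $\sigma_N$ converges at the stated rate, and the limit inherits~\eqref{ellip}.

To identify the limit, let $\ph'$ now be the massless dynamic on $\T_N$, modulo constants, started in equilibrium and driven by $B$. The argument for~\eqref{moments} gives $b'=\cO(1)$. Let $u$ be $\ph'-\ph$ minus its spatial mean. By the Poincar\'e inequality, $\E\|u(t)\|_2^2\le CN^{d+2}$. Moreover $\frac12\partial_t\|u\|_2^2=-\sum\cM+m\sum u\ph$. So the average of $\E\cM$ over space and a long time interval is at most $C\sqrt g/N$. The gradient of the finite-volume quantity in~\eqref{sigma} is therefore within $C(\sqrt g/N)^{1/2}$ of $D\sigma_N$. Both functions vanish at $0$.
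\end{proof}

\section{Large-scale regularity for the linearized equation}\label{s:reg}

In this section equations are posed on $\Z^d$, with periodic coefficients, and scales may exceed $N$.

\subsection{Local inequalities}

Define $s_-<2<s_+$ by $1/s_\pm=1/2\mp1/(4d+8)$, and fix $s_0\in(s_-,2)$. Note that $s_+<3$. Let $\pm\partial_tu=\cL u+\f$ in the cylinders appearing below. Use the spatial Poincar\'e inequality, and the equation for the time derivative of a smooth spatial average. This gives
\begin{equation}\label{poinc}
\|u-(u)_{Q_h}\|_{\uL^q(Q_h)}\le Ch\big\|W|\nabla u|+h|\f|\big\|_{\uL^q(Q_{2h})},\qquad q=1,2.
\end{equation}
When convenient we extend $u$ to $\R^{1+d}$ as a piecewise constant function of space. Let $u_h$ be its mollification at parabolic scale $h\in[1,R]$. Summing~\eqref{poinc} with $q=1$ over dyadic scales bounds $|u-u_h|$ by the convolution of $W|\nabla u|+h|\f|$ with $C|X|^{-d-1}\mathbf 1_{\{|X|\le Ch\}}$. By Young's inequality,
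\begin{equation}\label{sob}
\|u-u_h\|_{\uL^{s_+}(Q_R)}\le C(hR)^{1/2}\big\|W|\nabla u|+R|\f|\big\|_{\uL^{s_-}(Q_{CR})}.
\end{equation}
The same holds with $h=R$ and $(u)_{Q_R}$ in place of $u_h$.

Fix a large $k=k(d)$. Call a cylinder of radius $R$ \emph{regular} if $W\le R^{1/2}$ on it and the average of $W^k$ is at most $C_k$. By Corollary~\ref{c:avg}, this holds w.o.p. Suppose that $R$ is large and that $Q_{3R}$ lies in a regular cylinder of radius at most $CR$. Then
\begin{align}
(\cE_u)_{Q_R}^{1/2}&\le CR^{-1}\inf_{a\in\R}\|u-a\|_{\uL^{s_+}(Q_{3R})}+CR\|\f\|_{\uL^2(Q_{3R})},\label{cacc}\\
\big\|W|\nabla u|\big\|_{\uL^{s_-}(Q_R)}&\le C\|\cE_u^{1/2}\|_{\uL^{s_0}(Q_{3R})}+C\|\f\|_{\uL^2(Q_{3R})}.\label{modloc}
\end{align}
For~\eqref{cacc}, test with $\chi^2(u-a)$ for a cutoff $\chi$. The cutoff terms that are not absorbed are bounded by $CR^{-2}W$ times the values of $(u-a)^2$ at neighbouring sites, and H\"older's inequality applies. For~\eqref{modloc}, use $W|\nabla u|\le W^{3/2}\cG_u^{1/2}$, H\"older's inequality and the square root of~\eqref{mod}, whose kernel is summable.

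\subsection{Approximate correctors}

\begin{lemma}\label{l:approx}
There is $\beta>0$ such that the solution of~\eqref{corr} with $\nu=R^{-2}$ satisfies, w.o.p.,
\[
\|\psi\|_{\uL^2(Q_R)}\le R^{1-\beta/2},\qquad\|\q\|_{\uL^2(Q_R)}\le R^{\beta/4},\qquad\max_{X\subset Q_R}\big|(\q)_{Q_h(X)}-\Ab_\nu e\big|\le R^{-\beta},
\]
where $h:=R^{1-\beta}$.
\end{lemma}

\begin{proof}
Put $\ell:=\lceil R^{6\eta}\rceil$, $L_1:=R^{1+\eta}$ and $L_2:=R^{1+2\eta}$. Let $\Omega_1$ be the event that $\psi$ grows at most polynomially, that $W(X)\le(R+|X|)^\eta$ for all $X$, and that all cylinders in $Q_{R^2}$ of integer radius at least $\ell$ are regular. It holds w.o.p. Steps 1 to 3 take place on $\Omega_1$.

\smallskip
\emph{Step 1. A weighted energy estimate.} For $L\in\{L_1,L_2\}$, let $\pi_L:=\exp(-(1+|t|/L^2+|x|^2/L^2)^{1/4})$. Then $|\partial_t\ln\pi_L|+W|\nabla\ln\pi_L|^2\le CL^{\eta-2}\ll R^{-2}$, and $\pi_L$ varies by a bounded factor on each $\cN(X)$. Let $u$ grow polynomially and solve $(\partial_t+R^{-2}-\cL)u=\nabla\cdot G$. Apply Remark~\ref{r:osc} and test with $\pi_Lu$. The terms containing derivatives of $\pi_L$ are absorbed using the mass, and the term $\pi_LG\cdot\nabla u$ using~\eqref{mod}. We get
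\begin{equation}\label{weighted}
\iint\pi_L\big(\cG_u+R^{-2}u^2\big)\le C\sum_X\pi_L(X)(R+|X|)^{C\eta}[G]_X^2.
\end{equation}
In particular,
\begin{equation}\label{psibound}
\iint\pi_{L_2}\big(\cG_\psi+R^{-2}\psi^2\big)\le R^{d+2+C\eta}.
\end{equation}

\emph{Step 2. A Meyers estimate.} The function $u:=e\cdot x+\psi$ solves $\partial_tu=\cL u+\f$ with $\f=-R^{-2}\psi$. By~\eqref{psibound} and~\eqref{sob}, both $(\cE_u)_{Q_{CL_2}}$ and $L_2\|\f\|_{\uL^{s_+}(Q_{CL_2})}$ are at most $R^{C\eta}$. Combining~\eqref{cacc}, \eqref{sob} and~\eqref{modloc}, we obtain, for cylinders $Q\subset Q_{CL_2}$ of radius at least $\ell$,
\[
(\cE_u)_Q\le C\big(\cE_u^{s_0/2}\big)_{CQ}^{2/s_0}+CL_2^2\,(\f^2)_{CQ}.
\]
Replace $\cE_u$ by its averages $\bar\cE$ over a tiling by translates of $Q_\ell$. By Jensen's inequality the estimate persists, with larger constants. As $\bar\cE$ is constant on tiles, it now holds for smaller cylinders of $\R^{1+d}$ too. Apply (T5), the bound $\cE_u\le C\ell^{d+2}\bar\cE$ and~\eqref{mod}. For some $\delta>0$ independent of $\eta$, we find
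\begin{equation}\label{meyers}
\frac1{|Q_{2L_2}|}\sum_{X\subset Q_{2L_2}}|\nabla\psi|_X^{2+\delta}\le R^{C\eta}.
\end{equation}

\emph{Step 3. Comparing two realizations.} Let $B,B'\in\Omega_1$ satisfy~\eqref{close} at scale $L_2$. The function $u:=\psi-\psi'$ solves the equation of Step 1 with $G:=(\A-\A')(e+\nabla\psi')$, and $\q-\q'=\A\nabla u+G$. By~\eqref{product} and the equation for $\psi'$,
\[
[G]_X\le C(R+|X|)^\eta\,[\A-\A']_X\max_{|Y-X|\le4}(1+|\nabla\psi'|_Y).
\]
By H\"older's inequality, \eqref{close} and~\eqref{meyers}, the average of $[G]_X^2$ over $Q_{L_2}$ is at most $R^{C\eta-\alpha}$, where $\alpha:=\delta/(14+7\delta)$. Apply~\eqref{weighted} with $L=L_1$. Outside $Q_{L_2}$ we have $\pi_{L_1}\le\pi_{L_2}\exp(-c(|X|/L_1)^{1/2})$, so this region is negligible by~\eqref{psibound}. Thus
\begin{equation}\label{compare}
\frac1{|Q_R|}\sum_{X\subset Q_R}\big([\q-\q']_X^2+R^{-2}\|\psi-\psi'\|_X^2\big)\le R^{C\eta-\alpha}.
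\end{equation}

\emph{Step 4. Concentration.} Set $\beta:=\alpha/(2d+12)$ and take $\eta$ small. Let $\Xi$ be $R^{-1}(\psi)_{Q_h}$ or a component of $(\q)_{Q_h}$. Then~\eqref{compare} implies $|\Xi-\Xi'|\le R^{-2\beta}$. Let $a$ be a median of $\Xi$. Proposition~\ref{p:couple}, applied to $\Omega_1\cap\{\Xi\le a\}$ and to $\Omega_1\cap\{\Xi\ge a\}$, shows that $|\Xi-a|\le R^{-2\beta}$ w.o.p. By~\eqref{ellip}, $\Xi$ is bounded in $L^{3/2}(\PP)$. Hence $|\Xi-\E\Xi|\le3R^{-2\beta}$ w.o.p.

Stationarity and a union bound give the third assertion. Since $\E\psi=0$, they also give $|(\psi)_{Q_h(X)}|\le R^{1-\beta}$ for $X\subset Q_R$. The first two assertions now follow from~\eqref{psibound} and from~\eqref{poinc} applied to $e\cdot x+\psi$.
\end{proof}

\subsection{The Lipschitz estimate}

\begin{proposition}\label{p:lip}
There are variables $\cX(X)=\cO(1)$ such that, for $R\ge C$ and every solution of $\pm\partial_tu=\cL u$ in $Q:=Q_R(X)$,
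\begin{equation}\label{lip}
|\nabla u|_X^2\le\cX(X)(\cG_u)_Q,\qquad|u|_X^2\le\cX(X)(u^2+R^2\cG_u)_Q,\qquad|u|_X\le\cX(X)\|u\|_{\uL^{s_+}(Q)}.
\end{equation}
\end{proposition}

\begin{proof}
Take $X=0$ and define
\[
\Osc(R):=R^{-1}\inf_{a\in\R}\|u-a\|_{\uL^{s_+}(Q_R)},\qquad\Ex(R):=R^{-1}\inf_l\|u-l\|_{\uL^{s_+}(Q_R)},
\]
where $l$ ranges over the affine functions of $x\in\R^d$. We prove the third inequality together with $|\nabla u|_0\le\cX\Osc(R)$. The other two then follow from~\eqref{sob}, H\"older's inequality and Corollary~\ref{c:avg}. The two statements to be proved involve only $\A$, whose law is invariant under time reversal. So we may assume that $-\partial_tu=\cL u$.

\smallskip
\emph{Step 1. The flux of $u$.} Call $R$ good if $Q_R$ is regular, $W\le R^{\beta/8}$ on $Q_R$, and the conclusion of Lemma~\ref{l:approx} holds for the pairs $(\psi_j,\q_j)$ associated with $e=e_j$. Let $R$ be good and large, and put $\Ab:=\Ab_{R^{-2}}$. Normalize $u$ so that $\|u\|_{\uL^{s_+}(Q_R)}=R\,\Osc(R)=R$. By~\eqref{cacc}, \eqref{modloc} and~\eqref{mod}, the function $W|\nabla u|$ is bounded by $C$ in $\uL^{s_-}(Q_{cR})$ and by $CR^{\beta/4}$ in $\uL^2(Q_{cR})$.

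Let $\zeta$ be smooth and supported in $Q_{cR/2}$, and write $v^i:=v(\cdot+e_i)$. Expanding $\iint\partial_t(\zeta u\psi_j)=0$, as in the Murat--Tartar method of oscillating test functions, gives
\[
\iint\zeta\,(\A\nabla u-\Ab^t\nabla u)_j=\iint(\partial_t\zeta-R^{-2}\zeta)u\psi_j+\sum_i\iint\nabla_i\zeta\,\big(\psi_j^i(\A\nabla u)_i-u^i(\q_j-\Ab e_j)_i\big).
\]
Suppose that $|\partial_t^a\nabla^l\zeta|\le R^{-2a-l}$ for $a\le1$ and $l\le2$. The terms containing $\psi_j$ are then at most $CR^{-\beta/4}|Q_R|$. Tile by translates of $Q_h$, with $h=R^{1-\beta}$. By~\eqref{poinc}, $u^i\nabla_i\zeta$ differs from its averages on the tiles by at most $CR^{-3\beta/4}$ in $\uL^2$, and it is bounded by $C$ in $\uL^2$. The last two estimates of Lemma~\ref{l:approx} then bound the remaining term. So the whole right side is at most $CR^{-\beta/4}|Q_R|$.

\smallskip
\emph{Step 2. Approximation.} Let $\varrho:=R^{1-\gamma}$. Take for $\zeta$ the finite differences of the translates of the mollifier at scale $\varrho$, multiplied by the appropriate power of $R$. On a cylinder of radius comparable to $R$, Step 1 gives
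\[
|\partial_tu_\varrho+\nabla\cdot\Ab^t\nabla u_\varrho|\le CR^{-1-\beta/4+C\gamma}.
\]
Replacing finite differences by derivatives costs $CR^{-2+C\gamma}$. Let $v$ solve $\partial_tv+\Ab:D^2v=0$ in this cylinder, with boundary data $u_\varrho$. The equation is uniformly parabolic backward in time, by~\eqref{ellip}. For $\gamma$ small, the maximum principle and~\eqref{sob} give $\|u-v\|_{\uL^{s_+}}\le CR^{1-\gamma/2}$. The interior estimates for $v$ then yield a constant $\theta\in(0,1/2)$ such that, at all large good scales,
\begin{equation}\label{excess}
\Ex(\theta R)\le\tfrac12\Ex(R)+CR^{-\gamma/2}\Osc(R).
\end{equation}

\emph{Step 3. Iteration.} We restrict to scales that are powers of $1/\theta$. Let $R_*$ be the smallest such scale, above a large constant, from which on all scales are good. Then $R_*=\cO(1)$. For $R\ge R_*$, let $O$ be the maximum of $\Osc$ over the scales in $[R_*,R]$. By~\eqref{excess}, the sum of $\Ex$ over these scales is at most $C\Osc(R)+CR_*^{-\gamma/2}O$. The slopes of the best affine approximations at consecutive scales differ by at most $C\Ex$. Hence $O\le C\Osc(R)+CR_*^{-\gamma/2}O$, and so $O\le C\Osc(R)$.

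Summing the differences of averages gives also $\|u\|_{\uL^{s_+}(Q_{R_*})}\le C\|u\|_{\uL^{s_+}(Q_R)}$. Finally, the equation implies that for every $R\ge C$ and $a\in\R$,
\[
|u-a|_0+|\nabla u|_0\le CR_*^C\big(\max_{Q_3}W\big)\|u-a\|_{\uL^{s_+}(Q_{R\wedge R_*})}.\qedhere
\]
\end{proof}

\section{Sensitivity of the flux of the Langevin dynamic}\label{s:sens}

In this section and the next, cells belong to $\Z\times\T_N$ and $|X|$ is computed with the distance of the torus. Let
\[
\omega_k(X):=|X|^{-k}e^{-c|X|/N},
\]
where $c$ may decrease from line to line. Summation over dyadic annuli gives
\begin{equation}\label{conv}
\omega_k*\omega_l\le C\omega_{k+l-d-2}\quad\text{if }k,l<d+2<k+l,\qquad\sum\omega_{d+1}\le CN,\qquad\sum\omega_d^2\le Cg,
\end{equation}
and
\begin{equation}\label{far}
\sum_{Y:\,|X-Y|\ge c(|X|\wedge N)}\omega_{d+2}(X-Y)\,\omega_{d+1}(Y)\le C\omega_{d+1}(X).
\end{equation}
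From now on $\psi:=e\cdot\partial_p\ph_p$.

\subsection{Heat kernel estimates}

\begin{proposition}\label{p:heat}
With suprema over $(t,x)\in X$ and $(s,y)\in Y$,
\[
\sup|\nabla_xP(t,x;s,y)|=\cO(\omega_{d+1}(X-Y)),\qquad\sup|\nabla_x\nabla_yP(t,x;s,y)|=\cO(\omega_{d+2}(X-Y)).
\]
Moreover $|\nabla\psi|_X=\cO(1)$. Each of these three functions obeys the same bound for its total variation on a cell in any one time variable.
\end{proposition}

\begin{proof}
Let $P^0:=e^{m(t-s)}P$. It suffices to bound its gradients by the corresponding powers of $R:=c(|X-Y|\wedge N)$. As $|P^0|\le1$, we may assume that $R$ is large. Fix $(t,x)\in X$, and let $v(s,y)$ be a component of $\nabla_xP^0(t,x;s,y)$. Let $u$ be as in~\eqref{energy}, with sources supported in $Q_R(Y)$. The corresponding component of $\nabla u(t,x)$ is $\iint(v\f-\nabla v\cdot G)$. By~\eqref{lip} and~\eqref{energy},
\[
|\nabla u|_X^2\le C\cX(X)R^{-d-2}\Big(\sum_{Y'}W(Y')\|G\|_{Y'}^2+R^2\iint\f^2\Big).
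\]
By duality, $(\cG_v+R^{-2}v^2)_{Q_R(Y)}\le C\cX(X)R^{-2d-4}$. Since $v$ solves the backward equation in $Q_R(Y)$, \eqref{lip} gives $|\nabla v|_Y^2+R^{-2}|v|_Y^2\le C\cX(X)\cX(Y)R^{-2d-4}$.

Next, let $l$ be periodic with $|\nabla l|\le C$ and $l(x)=e\cdot x$ on $\Lambda_{N/4}$. Then $(\partial_t+m-\cL)(\psi+l)=\nabla\cdot\A(e-\nabla l)+ml$. Hence
\[
|e+\nabla\psi|_0=\cO\Big(\sum_{|Y|\ge N/5}\omega_{d+2}(Y)+N^{-1}\sum_Y\omega_{d+1}(Y)\Big)=\cO(1).
\]
The bounds on total variations follow from the equations. The jump of $P$ at $t=s$ only concerns $|X-Y|\le C$.
\end{proof}

The kernel $\omega_{d+2}$ just fails to be summable. The next lemma removes the resulting logarithm, which would spoil the rate in dimension two. Its proof is one step of the argument of Caffarelli and Peral~\cite{CP}.

\begin{lemma}\label{l:CZ}
Let $Q$ be a cylinder of radius at most $N$. Let $G$ be a random field supported in $Q$ with $[G]_X=\cO(1)$. The solution of $(\partial_t+m-\cL)u=\nabla\cdot G$ that vanishes in the remote past satisfies $\E\sum_{X\subset Q}|\nabla u|_X^{7/2}\le C|Q|$.
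\end{lemma}

\begin{proof}
Centre $Q$ at time $0$. Using Remark~\ref{r:osc} and multiplying by $e^{mt}$, we may drop the mass and assume $|G|_X=\cO(1)$, with a slightly larger support. By~\eqref{energy}, $\E\sum\cG_u\le C|Q|$. Let $G^*$ be the uncentred maximal function of $W(X)|G|_X^2$ over cylinders. Then $\E\sum(G^*)^q\le C_q|Q|$ for $q>1$.

Fix $\lambda\ge1$ and $\eta=1/20$. Around each cell with $\cG_u>C\lambda$, take the largest cylinder of dyadic radius on which the average of $\cG_u$ exceeds $\lambda$. Vitali's lemma gives cylinders $Q^i$ of radius at least $C$ that cover these cells and satisfy
\[
\sum_i|Q^i|\le C\lambda^{-1}\sum\cG_u,\qquad(\cG_u)_{3Q^i}\le\lambda.
\]
Let $u_i$ be the solution with source $G\mathbf 1_{3Q^i}$. By~\eqref{energy}, $\sum\cG_{u_i}\le C|Q^i|\min_{Q^i}G^*$.

Consider a cell $X$ at which $\cX$, $W$ and $G^*$ are at most $\lambda^\eta$, and $|\nabla u|_X^2>C_1\lambda^{1+\eta}$ with $C_1$ large. It lies in some $Q^i$. Applying~\eqref{lip} to $u-u_i$ gives $|\nabla(u-u_i)|_X^2\le C\lambda^{1+\eta}$, and so $\cG_{u_i}(X)\ge\lambda$. Thus $Q^i$ contains at most $C\lambda^{\eta-1}|Q^i|$ such cells. Adding the cells where $\cX$, $W$ or $G^*$ exceeds $\lambda^\eta$, we obtain
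\[
\E\,\#\{X\subset Q:|\nabla u|_X^2>C_1\lambda^{1+\eta}\}\le C\lambda^{\eta-2}|Q|.
\]
This suffices, because $2(2-\eta)/(1+\eta)>7/2$.
\end{proof}

\subsection{The sensitivity estimate}

Define the centred flux
\[
J_p:=DV(b_p)-D\sigma_N(p)-\nabla\ph_p.
\]

\begin{proposition}\label{p:sens}
For all cells $X,Z$ and all $(s,z)\in Z$,
\[
\big\|[\Mal_{s,z}\partial_pJ_p]_X\big\|_{L^3}\le C\omega_{d+1}(X-Z),\qquad[\Mal_{s,z}\partial_pJ_p]_X=\cO(\omega_{d+3/4}(X-Z)).
\]
\end{proposition}

\begin{proof}
Differentiating~\eqref{corr} gives
\[
(\partial_t+m-\cL)\Mal_{s,z}\psi=\nabla\cdot G^{s,z},\qquad G^{s,z}:=\sqrt2\,D^3V(b)\big(\nabla P(\cdot;s,z),\,e+\nabla\psi\big).
\]
Moreover $\Mal_{s,z}(e\cdot\partial_pJ_p)=G^{s,z}+(\A-I_d)\Mal_{s,z}\nabla\psi$. By~\eqref{product}, \eqref{davie} and Proposition~\ref{p:heat}, $[G^{s,z}]_Y=\cO(\omega_{d+1}(Y-Z))$. It remains to estimate, for fixed $(t,x)\in X$,
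\[
v(s,z):=\Mal_{s,z}\nabla\psi(t,x)=-\iint\nabla_x\nabla_yP(t,x;t',y)\,G^{s,z}(t',y).
\]
By the same three results, the cell $Y$ contributes $\cO(\omega_{d+2}(X-Y)\omega_{d+1}(Y-Z))$ to this integral. Since $\omega_{d+2}\le\omega_{d+7/4}$, the second claim follows from~\eqref{conv}.

For the first claim it suffices to show $\|v(s,z)\|_{L^{13/4}}\le C\omega$, where $\omega:=\omega_{d+1}(X-Z)$. We may assume that $R:=c(|X-Z|\wedge N)$ is large. Split $G^{s,z}$ into its parts inside and outside $Q_{4R}(X)$. Lemma~\ref{l:CZ} for the first part and~\eqref{far} for the second give $\E(|\Mal_{s,z}\nabla\psi|^{7/2})_{Q_{2R}(X)}\le C\omega^{7/2}$. By stationarity we can move the point of differentiation instead of the point of evaluation. Hence
\begin{equation}\label{avgv}
\E\big(|v|^{7/2}\big)_{Q_R(Z)}\le C\omega^{7/2}.
\end{equation}
Let $v_1$ be the contribution to $v$ of the cells $Y\subset Q_{4R}(X)$. By~\eqref{far}, $v-v_1=\cO(\omega)$ at each point of $Q_R(Z)$. So $v_1$ also satisfies~\eqref{avgv}. It is a superposition of the functions $P(t',y;\cdot)$ with $(t',y)$ away from $Q_R(Z)$. Therefore $e^{-ms}v_1(s,z)$ solves the backward equation in $Q_R(Z)$. As $mR^2\le1$, the third inequality of~\eqref{lip} and H\"older's inequality give $\|v_1(s,z)\|_{L^{13/4}}\le C\omega$.
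\end{proof}

\section{Optimal hydrodynamic limit}\label{s:hydro}

We use microscopic units. The field $\Phi(t,x):=Nu^\ep(t/N^2,x/N)$ solves $d\Phi=\nabla\cdot DV(\nabla\Phi)\,dt+\sqrt2\,dB$ on $\T_N$. We extend $B$ to negative times and let it drive all the $\ph_p$.

\subsection{The homogenized equation}

Modify $\bar\sigma$ outside the ball of radius $\|\nabla f\|_\infty$ so that it becomes uniformly convex with bounded Hessian, and solve the corresponding equation. Comparison with translates gives $|\nabla\bar u|\le\|\nabla f\|_\infty$. So $\bar u$ solves~\eqref{PDE}, and uniqueness follows from monotonicity. The spatial difference quotients of $\bar u$ solve uniformly parabolic equations in divergence form. The energy estimate and the De Giorgi--Nash theorem thus apply to $\nabla\bar u$. Testing~\eqref{PDE} with $\partial_t\bar u$ bounds this function in $L^2$. In particular, $\bar U(t,x):=N\bar u(t/N^2,x/N)$ satisfies
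\begin{equation}\label{H2}
\int_0^\infty\int_{N\T}\big(|D^2\bar U|^2+|\partial_t\bar U|^2\big)\le CN^d.
\end{equation}
For $X=(n,x)\in\Z\times\T_N$, let $p(X)$ be the average of $\nabla\bar U(|t|,\cdot)$ over $[n,n+1]\times(x+[0,1]^d)$. There is $\gamma\in(0,1/2]$ such that
\begin{equation}\label{preg}
\sum_X|p(X+Y)-p(X)|^2\le CN^d|Y|^2,\qquad|p(X+Y)-p(X)|\le\frac{C|Y|^\gamma}{(1+n)^{\gamma/2}}\quad\text{if }n\ge0.
\end{equation}
The second bound is the interior H\"older estimate. The first follows from~\eqref{H2}; for time increments $v$ of $\bar U$, use $\|\nabla v\|_{L^2}^2\le\|v\|_{L^2}\|\Delta v\|_{L^2}$.

Let $U(t,x)$ be the average of $\bar U(t,\cdot)$ over the cube $x+[0,1]^d$. Let $\bar F_i(t,x)$ be the average of $\partial_i\bar\sigma(\nabla\bar U)$ over the face that this cube shares with its translate by $e_i$. Then $\partial_tU=\nabla\cdot\bar F$ on the lattice, and $|U-\bar U|+|\partial_tU|\le C$. By~\eqref{H2} and the Poincar\'e and trace inequalities, the function
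\begin{equation}\label{discr}
|\nabla U-p|+|\bar F-D\bar\sigma(p)|
\end{equation}
has squared norm at most $CN^d$ in $L^2((0,\infty)\times\T_N)$. By the H\"older estimate, it is at most $C(1+t)^{-\gamma/2}$ pointwise.

\subsection{Construction of the two-scale expansion}

On each cell $X$, set $\hat J:=J_{p(X)}$ and $\hat b:=b_{p(X)}$. Let $\Gamma$ be the fundamental solution of $\partial_t+m-\Delta$ on $\T_N$. Let $w$ be the solution, given by convolution with $\Gamma$, of
\begin{equation}\label{w}
dw=\big((\Delta-m)w+\nabla\cdot\hat J\big)dt+\sqrt2\,dB\qquad\text{on }\R\times\T_N.
\end{equation}
Our approximation of $\Phi$ is $U+w$. Its defect is the commutator
\[
\rho:=\nabla w-\nabla\ph_{p(X)}\qquad\text{on the cell }X.
\]

\begin{lemma}\label{l:comm}
We have $\|w(t,x)\|_{L^3}\le C\sqrt g$ and $\iint\|\rho\|_{L^3}^2\le CN^dg$. Moreover $|\rho|_X=\cO((1+n)^{-\gamma/4})$ for $n\ge0$.
\end{lemma}

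\begin{proof}
For a fixed slope $p_0$, the field $\ph_{p_0}$ solves~\eqref{w} with $J_{p_0}$ in place of $\hat J$. Hence
\[
w-\ph_{p_0}=\Gamma*\nabla\cdot(\hat J-J_{p_0}).
\]
This field is centred. On a cell $Y$, the difference $\hat J-J_{p_0}$ is the integral of $\partial_pJ_p$ along the segment from $p_0$ to $p(Y)$. The kernels $\nabla\Gamma$ and $\nabla\nabla\Gamma$, and their total variations on cells, satisfy the classical bounds $C\omega_{d+1}$ and $C\omega_{d+2}$. We combine these facts with~\eqref{product}, Proposition~\ref{p:sens} and the last inequality of (T3).

The choice $p_0=0$ gives $\|w-\ph_0\|_{L^3}^2\le C\sum(\omega_{d+1}*\omega_{d+1})^2\le Cg$. With Proposition~\ref{p:size}, this is the first claim. For $(t,x)\in X$, the choice $p_0=p(X)$ gives
\[
\|\rho(t,x)\|_{L^3}^2\le C\sum_Z\Big(\sum_Y\omega_{d+2}(Y)\,|p(X+Y)-p(X)|\,\omega_{d+1}(Y-Z)\Big)^2.
\]
Sum over $X$. By Minkowski's inequality and~\eqref{preg}, the result is at most $CN^d\sum(\omega_{d+1}*\omega_{d+1})^2\le CN^dg$.

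Using instead the second bounds in~\eqref{preg} and in Proposition~\ref{p:sens}, we get
\[
\|\rho(t,x)\|_{L^q}^2\le C_q(1+n)^{-\gamma}\sum(\omega_{d+2-\gamma}*\omega_{d+3/4})^2\le C_q(1+n)^{-\gamma}.
\]
In particular $\nabla w=\cO(1)$. The noise cancels in $\rho$, and the equations give $\partial_t\rho=\cO(1)$ inside each cell. We conclude with $|\rho|_X^2\le\int_n^{n+1}(|\rho|^2+2|\rho||\partial_t\rho|)\,dt$.
\end{proof}

Put $u:=\Phi-U-w$. Let $F$ and $\cM$ be associated with $b_1:=\hat b$ and $b_2:=\nabla\Phi$. Since $\nabla w+\hat J=\rho+DV(\hat b)-D\sigma_N(p)$, we have
\begin{equation}\label{eq:u}
\partial_tu=\nabla\cdot(F-R_1)+mw,\qquad b_2-b_1=\nabla u+R_2,
\end{equation}
where $R_1:=\rho+\bar F-D\sigma_N(p)$ and $R_2:=\rho+\nabla U-p$. From now on, time is restricted to $[0,N^2)$. Lemma~\ref{l:comm}, Proposition~\ref{p:sigma} and the bounds on~\eqref{discr} give
\begin{equation}\label{errors}
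\iint\big\||R_1|+|R_2|+m|w|\big\|_{L^3}^2\le CN^dg,\qquad|R_1|_X+|R_2|_X=\cO((1+n)^{-\gamma/4}).
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

\emph{Step 1. Good cells.} At the cell $X$, let $\tau$, $\cN$ and $\tW$ refer to the slope $p(X)$. Put $\mathsf r_X:=|\hat b-b_{p(X)}|+|R_2|$. By Proposition~\ref{p:heat},
\begin{equation}\label{blip}
|\hat b-b_{p(X)}|_Y=\cO(|p(Y)-p(X)|).
\end{equation}
Fix a small constant $c_0$. Call $X=(n,x)$ \emph{good} if
\[
n+\tau(X)\le N^2,\qquad\mathsf r_X\le\tW(X)^{-1}\text{ on }\cN(X),\qquad|R_1|_X\le c_0\tW(X)^{-d-4}.
\]
By~\eqref{preg}, \eqref{errors}, \eqref{blip} and Markov's inequality with a large exponent,
\begin{equation}\label{bad}
\PP[X\text{ is not good}]\le C(1+n)^{-8}+C(N^2-n)^{-8}.
\end{equation}
At a good cell, Lemma~\ref{l:nonlin} applies to~\eqref{eq:u} with $\f=mw-\nabla\cdot R_1$. Let $\mathsf M_X$ and $\mathsf E_X$ be the quantities defined there, and let $\mathsf I:=\iint\cM$. Since $|X-Y|\le\tW(X)$ on $\cN(X)$,
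\begin{equation}\label{sums}
\sum_{X\text{ good}}\tW(X)^{-d-3}\mathsf M_X\le C\mathsf I,\qquad\E\sum_{X\text{ good}}\tW(X)^2\mathsf E_X\le CN^dg.
\end{equation}
For the second bound, dominate $\mathbf 1_{\{Y\subset\cN(X)\}}$ by $(\tW(X)/|X-Y|)^{d+5}$. Then use H\"older's inequality with~\eqref{errors}, \eqref{blip} and~\eqref{preg}.

\smallskip
\emph{Step 2. The energy estimate.} Let $\mathsf S:=\sup_t\|u(t)\|_2$. Testing~\eqref{eq:u} with $u$ gives
\[
\mathsf S^2+\mathsf I\le C\|u(0)\|_2^2+C\iint\big(|F\cdot R_2|+|R_1||\nabla u|+m|w||u|\big).
\]
We have $|u(0)|\le C+|w(0)|$ and $\iint m|w||u|\le\mathsf S\int m\|w\|_2\,dt$. By~\eqref{young} with $z=\pm R_2/c_0$,
\[
|F\cdot R_2|\le c_0\cM+C_{c_0}(1+|\hat b|+|R_2|)^r|R_2|^2.
\]
On a good cell, Lemma~\ref{l:nonlin} and Young's inequality give
\[
\|R_1\|_X|\nabla u|_X\le2c_0\tW^{-d-3}\mathsf M_X+C_{c_0}\tW^{d+5}\|R_1\|_X^2+\mathsf E_X.
\]
On the other cells we use $\|\nabla u\|_2\le C\mathsf S$. They contribute at most $C\mathsf S\int\|R_1\mathbf 1_{\text{not good}}\|_2\,dt$. By~\eqref{errors} and~\eqref{bad}, this time integral has $L^2(\PP)$ norm at most $CN^{d/2}$.

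Choose $c_0$ small, absorb $\mathsf S$ and $\mathsf I$, and take expectations. Using H\"older's inequality, Lemma~\ref{l:comm}, \eqref{errors} and~\eqref{sums}, we obtain
\begin{equation}\label{final}
\E[\mathsf S^2+\mathsf I]\le CN^dg.
\end{equation}

\emph{Step 3. The upper bound.} Let $\Xi(t):=N^{-d/2}\|\Phi(t)-\bar U(t)\|_2=N\,\Err_\ep(t/N^2)$. By~\eqref{final} and Lemma~\ref{l:comm}, $\E\Xi(t)\le C\sqrt g$. Because $DV$ is monotone, shifting the noise by $h$ changes $\Phi(t)$ by at most $\sqrt2\int_0^t\|h\|_2\le\sqrt2N\|h\|_{L^2}$ in $\ell^2$. So $\Xi(t)$, its supremum in time and its root mean square in time are all $\sqrt2N^{1-d/2}$-Lipschitz in $h$. By (T3) and a union bound over the times $t_k:=k/N$,
\[
\E\max_k\Xi(t_k)\le C\sqrt g+CN^{1-d/2}\sqrt{\ln N}\le C\sqrt g.
\]
For $t\ge t_k$, put $v(t):=U(t_k)+\sqrt2(B_t-B_{t_k})$. Monotonicity gives
\begin{equation}\label{crude}
\|\Phi(t)-v(t)\|_2\le\|\Phi(t_k)-U(t_k)\|_2+\int_{t_k}^t\|\nabla\cdot DV(\nabla v(s))\|_2\,ds.
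\end{equation}
The maximum of $|B_t-B_{t_k}|$ over all sites, all $k$ and $t\in[t_k,t_{k+1}]$ is $\cO(1)$. Hence $\E\sup_t\Xi(t)\le C\sqrt g$, and (T3) gives~\eqref{upper}. For the finitely many small $N$ excluded by our convention, the bound on the expectation follows from~\eqref{crude} with $k=0$.

\smallskip
\emph{Step 4. The lower bound.} Write $\bar\E$ and $\bar\PP$ for expectation and probability when $(t,x)$ is also chosen uniformly in $[0,N^2)\times\T_N$, and let $X$ be its cell. On good cells, $1\wedge|\nabla u|_X\le2\tW(\mathsf M_X^{1/2}+\mathsf E_X^{1/2})$. The Cauchy--Schwarz inequality, with~\eqref{errors} and~\eqref{bad}--\eqref{final}, gives the local equilibrium estimate
\begin{equation}\label{localeq}
\bar\E\big[1\wedge|\nabla\Phi-\hat b|\big]\le C\sqrt g/N.
\end{equation}
Let $k:=\lfloor N^{1/4}\rfloor$ and $\delta_kv(x):=v(x+ke_1)-v(x)$. Sum~\eqref{localeq} along a segment of length $k$, and use~\eqref{blip} and~\eqref{preg}. We find
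\[
\bar\E\big[1\wedge|\delta_k\Phi-k\,p(X)\cdot e_1-\delta_k\ph_{p(X)}|\big]\le C(k\sqrt g+k^2)/N\le CN^{-1/2}.
\]
The expected Hessian of $H$ is at most $C(m-\Delta)$. By the Cram\'er--Rao inequality, the covariance of $\mu$ is at least $c(m-\Delta)^{-1}$. Thus $\delta_k\ph_p(t,x)$ has variance at least $cg$, and by (T1) its density is at most $Cg^{-1/2}$. Since $p(X)$ and $\bar U$ are deterministic, for $a\in(0,1)$,
\[
\bar\PP\big[|\delta_k(\Phi-\bar U)|\le a\sqrt g\big]\le Ca+Ca^{-1}N^{-1/2}.
\]
This is at most $1/2$ for $a$ small and $N$ large. Hence $\bar\E|\Phi-\bar U|\ge c\sqrt g$, and so $\E(\int_0^1\Err_\ep^2)^{1/2}\ge c\,\delta_\ep$. Now~\eqref{lower} follows from (T3).

\smallskip
\emph{Step 5. Removing the smoothness assumption.} Let $V$ satisfy~\eqref{H} and let $V_j$ be a sequence of mollifications. These are convex, have derivatives of polynomial growth, and satisfy our quantitative assumptions uniformly in $j$. At fixed $N$, the gradients of the massive and massless finite-volume surface tensions converge locally uniformly as $j\to\infty$. The rates in the proof of Proposition~\ref{p:sigma} are uniform in $j$. So that proposition holds for $V$, and $D\bar\sigma_j\to D\bar\sigma$ locally uniformly.

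By monotonicity, $\bar u_j\to\bar u$ in $L^\infty((0,1);L^2(\T))$. The convergence is uniform because the gradients are bounded. Monotonicity also gives $u_j^\ep\to u^\ep$ uniformly on $[0,1]\times\T^\ep$, almost surely. Thus~\eqref{upper} and~\eqref{lower} pass to the limit.\qed

\end{document}
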